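\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\e}{\mathrm{e}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ent}{\mathrm{ent}}
\newcommand{\Pen}{\mathrm{Pen}}
\newcommand{\TV}[2]{\left\| #1 - #2 \right\|_{\textsc{tv}}}

\title{Superlinear sample lower bounds for testing graphical models:\\ Ising models and exponential families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
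\maketitle

\begin{abstract}
We study the number of samples needed for identity testing in undirected graphical models. In the standard examples, a family with $k$ parameters is learned from about $k$ samples and tested from about $\sqrt{k}$. For Ising models on $n$ vertices this pattern predicts order $n$ samples, which was also the best known lower bound.

We show that the prediction is false. For every $\delta>0$, identity testing in total variation distance requires $n^{4/3-\delta}$ samples. On a known graph of maximum degree $d$ it requires $(nd)^{2/3-\delta}$ samples, for every $3\le d\le n$. These bounds are unconditional. They hold for antiferromagnetic models with no external field and polynomially bounded weights, and the visible model is easy to sample. For general exponential families of dimension $k$ we prove a lower bound of $\Omega(k^{2/3})$.

The proofs use a gadget that represents many orthogonal sign patterns in a space of small dimension. The same gadget shows that the $N\times N$ Walsh--Hadamard matrix has sign-rank $\Theta(\sqrt N)$, so the lower bound of Forster (2002) is tight up to a constant factor.
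\end{abstract}

\section{Introduction}

In the \emph{identity testing} problem, an algorithm receives the full description of a visible model and independent samples from a hidden model in the same family. It must decide whether the two distributions are equal or far apart. One solution is to learn the hidden model and then compare. The basic question is how much a tester can save over this approach.

Bez\'akov\'a, Blanca, Chen, \v{S}tefankovi\v{c} and Vigoda~\cite{BBCSV} studied this question for the \emph{running time}. Under complexity assumptions, they showed that testing antiferromagnetic Ising models and proper colorings is intractable in the regimes where structure learning is known to be hard. Their results were later extended to restricted Boltzmann machines and Potts models~\cite{BCSV}. In these reductions the obstacle is that basic statistics of the visible model are hard to compute. They say nothing about testers with unlimited time.

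We study the same question for the \emph{number of samples}. Here the known results follow a pattern, which we call the \emph{square-root law}: a family with $k$ parameters needs order $k$ samples to learn and order $\sqrt k$ samples to test. This is the case for arbitrary distributions on $k$ points~\cite{Paninski,VV} and for product distributions on $k$ bits~\cite{CDKS,DP}. Testing the covariance matrix of a Gaussian follows the same rate~\cite{CM}. Recently the law was established, up to logarithmic factors, for uniformity testing in the monomer-dimer model on graphs of bounded degree~\cite{YY}. We show that it fails by a polynomial factor for the Ising model.

\subsection{Lower bounds for the Ising model}

Let $G=(V,E)$ be a graph with edge weights $\beta\in\R^E$. The Ising model $(G,\beta)$ assigns to a configuration $\sigma\in\{+1,-1\}^V$ the probability
\[
\mu_{G,\beta}(\sigma)=\frac{1}{Z_{G,\beta}}\exp\Big(\sum_{\{i,i'\}\in E}\beta_{ii'}\,\Ind\{\sigma_i=\sigma_{i'}\}\Big),
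\]
where $Z_{G,\beta}$ is the partition function. As in~\cite{DDK}, different edges may have different weights, and an edge of weight zero is the same as a missing edge. The model is \emph{antiferromagnetic} if no weight is positive. We write $\cM(n,d)$ for the set of graphs with $n$ vertices and maximum degree at most $d$, and $\|\cdot\|_{\textsc{tv}}$ for total variation distance.

\begin{center}
\fbox{\parbox{0.88\textwidth}{
The input is a model $(G,\beta)$, a number $\eps>0$, and independent samples from a hidden model $(G^*,\beta^*)$ on the same vertices. With probability at least $3/4$, the tester must answer
\begin{enumerate}
\item \textsc{Yes}, if $\mu_{G,\beta}=\mu_{G^*,\beta^*}$;
\item \textsc{No}, if $\TV{\mu_{G,\beta}}{\mu_{G^*,\beta^*}}>\eps$.
\end{enumerate}}}
\end{center}

The problem was introduced, for the symmetrized Kullback--Leibler divergence, by Daskalakis, Dikkala and Kamath~\cite{DDK}. They gave testers that use polynomially many samples. For constant accuracy they proved a lower bound of $\Omega(\sqrt n)$ on a known graph and of $\Omega(n)$ on an unknown graph, the latter by hiding a random matching. Canonne, Diakonikolas, Kane and Stewart~\cite{CDKS} proved a lower bound of $\Omega(n/\eps^2)$ in total variation distance for tree-structured models of unknown structure. In the other direction, Devroye, Mehrabian and Reddad~\cite{DMR} showed that the optimal number of samples for learning an Ising model on a graph with edge set $E$ to distance $\eps$ is of order $|E|/\eps^2$. Hence $O(n^2/\eps^2)$ samples always suffice for testing, whatever the weights.

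As far as we know, no lower bound that is superlinear in $n$ was known for constant $\eps$. Stronger lower bounds exist when the distance is measured between the graphs~\cite{GNS}, but models with different graphs can have nearly identical distributions. Since the family has $\binom n2$ parameters, the square-root law predicts that the linear bound is the truth. Our first result refutes this.

\begin{thm}\label{thm:dense}
For every $\delta>0$ and all sufficiently large $n$, there is an antiferromagnetic Ising model on $n$ vertices for which every identity tester with $\eps=1/3$ needs more than $n^{4/3-\delta}$ samples.
\end{thm}

The difficulty does not come from searching for the hidden graph. The law fails even when the graph is known, and it fails at every density.

\begin{thm}\label{thm:known}
For every $\delta\in(0,2/3)$ there is a constant $C$ such that the following holds for all sufficiently large $n$, all $3\le d\le n$ and all $\eps\in[1/n,1/3]$. There are a graph $G=(V,E)\in\cM(n,d)$ and weights $\beta\in[-n^C,0]^E$ such that every identity tester for $(G,\beta)$ needs more than
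\[
\frac{(nd)^{2/3-\delta}}{\eps}
\]
samples. This is so even under the promise that $G^*=G$ and $\beta^*\in[-n^C,0]^E$.
\end{thm}

For instance, on a known graph of maximum degree $3$ the lower bound improves from $\sqrt n$ to $n^{2/3-\delta}$. Both theorems apply to testers with unbounded running time, so it does not help to be given the covariances of the visible model, as is assumed in~\cite{DDK}. Moreover, our visible models can be sampled, up to an exponentially small error, by circuits of linear size. The obstacle is therefore different from the one in~\cite{BBCSV}.

\subsection{Lower bounds for exponential families}

Let $\cX$ be a finite set and let $\Phi:\cX\to\R^k$. The \emph{exponential family} with statistic $\Phi$ consists of the distributions proportional to $\exp\langle\theta,\Phi(x)\rangle$, for $\theta\in\R^k$. The choice $\theta=0$ gives the uniform distribution. Every such family can be learned, and hence tested, from $O(k/\eps^2)$ samples by the minimum distance method~\cite{DL}. For general families our lower bound has no loss in the exponent.

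\begin{thm}\label{thm:expfam}
For every $k\ge24$ and $\eps\in(0,1/3]$, there is an exponential family with a $k$-dimensional statistic in which distinguishing the uniform distribution from the members at distance more than $\eps$ from it, with probability $3/4$, needs more than $k^{2/3}/(150\,\eps)$ samples.
\end{thm}

When $\eps=1/3$, the set $\cX$ in this theorem has $\Theta(k^{4/3})$ points. Uniformity on such a set can be tested against \emph{all} distributions with $O(k^{2/3})$ samples~\cite{VV}. Thus the promise that the hidden distribution has only $k$ parameters saves at most a constant factor.

\subsection{The sign-rank of the Walsh--Hadamard matrix}

The \emph{sign-rank} of a matrix $S$ with entries $\pm1$ is the least rank of a real matrix whose entries are nonzero and have the same signs as those of $S$. Forster~\cite{Forster} proved that an $N\times N$ sign matrix has sign-rank at least $N/\|S\|$, where $\|S\|$ is the spectral norm. For $N=2^r$, the Walsh--Hadamard matrix has entries $(-1)^{x\cdot y}$ for $x,y\in\F_2^r$, and Forster's bound for it is $\sqrt N$. Tensor powers of a rank-$3$ representation of the $4\times4$ matrix give the upper bound $O(N^{\log_43})$. We are not aware of an earlier upper bound of the form $N^{1/2+o(1)}$. Our gadget closes the gap.

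\begin{thm}\label{thm:signrank}
The $N\times N$ Walsh--Hadamard matrix has sign-rank between $\sqrt N$ and $3\sqrt N$. If $N$ is a power of $4$, its sign-rank is at most $2\sqrt N-1$.
\end{thm}

The unbounded-error communication complexity of a function is the base-$2$ logarithm of its sign-rank, up to an additive constant~\cite{PS}. So this complexity is $r/2+O(1)$ for the inner product of two $r$-bit strings.

\bigskip
Section~\ref{sec:main} states our main technical result, outlines its proof, and derives Theorems~\ref{thm:dense} and~\ref{thm:known}. Section~\ref{sec:planted} analyzes an auxiliary testing problem. Section~\ref{sec:proof} turns that problem into an Ising model, using a gadget whose properties are proved in Section~\ref{sec:gadget} along with Theorem~\ref{thm:signrank}. Theorem~\ref{thm:expfam} is proved in Section~\ref{sec:expfam}, and Section~\ref{sec:disc} lists what remains open.

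\section{Lower bounds for the Ising model}\label{sec:main}

Both Ising lower bounds come from one family of hidden models that are individually far from the visible model and collectively hard to tell from it. We write $\mu^{\otimes L}$ for the law of $L$ independent samples from $\mu$, and $\E_\omega$ for the average over a uniformly random $\omega\in\Omega$.

\begin{thm}\label{thm:main}
For every $\delta\in(0,2/3)$ there is a constant $C$ such that the following holds for all sufficiently large $n$, all $3\le d\le n$ and all $\eps\in[1/n,1/3]$. There are a graph $G=(V,E)\in\cM(n,d)$, a finite set $\Omega$, and weight vectors $\beta^0$ and $(\beta^\omega)_{\omega\in\Omega}$ in $[-n^C,0]^E$, whose Gibbs distributions $\mu_0$ and $\mu_\omega$ satisfy:
\begin{enumerate}
\item $\TV{\mu_0}{\mu_\omega}>\eps$ for every $\omega\in\Omega$;
\item $\TV{\mu_0^{\otimes L}}{\E_\omega\,\mu_\omega^{\otimes L}}\le 1/4$ for every $L\le (nd)^{2/3-\delta}/\eps$;
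\item $\mu_0$ is within distance $2\e^{-n}$ of the output of a Boolean circuit of size $O(n)$ on uniformly random bits.
\end{enumerate}
\end{thm}

\subsection{Main result for the Ising model: proof overview}

Take $\eps=1/3$ and $d=n$. We start from a problem that has no graph in it. A sample is a tuple $(c,\ell,b,v,u)$, where each of the first four coordinates is uniform on $q$ values and $u$ is a sign. In the visible distribution, $u$ is a fair coin. In the hidden one,
\[
u=\chi_c(\ell)\,s_c(b)\,H_{a_c}(v).
\]
Here $\chi_c$ and $s_c$ are secret sign vectors, and $H_{a_c}$ is a secret row of the $q\times q$ Walsh--Hadamard matrix. There are $2q^4$ possible samples, and a second moment calculation shows that $\Omega(q^2)$ samples are needed. The task is to approximate all of these distributions using only about $q^3$ parameters.

Fix $c$ and ignore $\ell$ for the moment. To make $u$ equal to the sign of a function $A(b,v)$, we put $\lambda uA(b,v)$ in the exponent, with $\lambda$ large. The functions $s(b)H_a(v)$ themselves span a space of dimension $q^2$, which is too large. Our gadget provides functions $A$ with the \emph{same signs} in a space of dimension $2q-1$. Regard $a$ and $b$ as integers. Then $A$ is a sum of terms indexed by an integer $z$, with magnitudes chosen so that the term $z=a+b$ dominates. Given $z$, the factor that knows $a$ can recover $b$ and supply $s(b)$. Likewise the factor that knows $b$ can recover $a$ and supply $H_a(v)$.

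This alone is not enough. The term $\lambda uA$ also multiplies the weight of $(b,v)$ by $\cosh(\lambda A(b,v))$, which varies enormously and would expose the hidden model. Subtracting $\ln\cosh(\lambda A(b,v))$ from the exponent repairs this, but it takes $q^2$ parameters and cancels the saving. This is where the index $\ell$ is used. Because $\cosh$ is even, the $q$ functions $\chi_c(\ell)A_c$ all need the \emph{same} correction, so we pay for it only once. Each value of $c$ now costs $O(q^2)$ parameters, for a total of $k=O(q^3)$. The lower bound $q^2$ is then of order $k^{2/3}$.

It remains to use only about $\sqrt k$ spins. We write each of the $k$ statistics in terms of products of two Boolean functions, taken from a list of about $q^{3/2}$ functions that have small circuits. For this we replace the integers $a$ and $b$ by integer vectors, with $a$ restricted to a code on a sphere. Each wire of the circuit becomes a variable, and strong interactions force it to take the correct value. Finally, we replace each variable by a path of alternating spins. This bounds the degree, removes the external field, and makes every weight nonpositive.

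Several ingredients are standard. The second moment method is that of Ingster and Suslina~\cite{IS} and Paninski~\cite{Paninski}. Spheres in a high-dimensional grid go back to Behrend~\cite{Behrend}, and our use of them is close in spirit to that of Alon, Moitra and Sudakov~\cite{AMS}. Controlling the sign of a sum through one dominant term is a familiar device in real and tropical geometry. Circuits have been encoded in Markov random fields before~\cite{BMV}, and we use Rosenberg's quadratic penalty~\cite{BH} for the gates. Our paths play the role of the degree-reducing gadget of~\cite{BBCSV}. The new steps are the low-dimensional sign representation and the sharing of its correction term.

\subsection{Consequences of the main result: proofs of Theorems~\ref{thm:dense} and~\ref{thm:known}}

\begin{proof}[Proof of Theorem~\ref{thm:known}]
Let the visible model be $(G,\beta^0)$ from Theorem~\ref{thm:main}, and suppose a tester uses $L\le(nd)^{2/3-\delta}/\eps$ samples. It answers \textsc{Yes} with probability at least $3/4$ under $\mu_0^{\otimes L}$. By part~1, it answers \textsc{Yes} with probability at most $1/4$ under each $\mu_\omega^{\otimes L}$, and hence under their average. These two laws are then at distance at least $1/2$, which contradicts part~2.
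\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
We may assume $\delta<1$. Apply Theorem~\ref{thm:known} with $d=n$, $\eps=1/3$, and $\delta/2$ in place of $\delta$.
\end{proof}

\section{Hardness of the planted sign problem}\label{sec:planted}

The following notation is used in the rest of the paper. Let $w,h\ge1$ be integers, and set
\[
m=2^w,\qquad K=wh,\qquad q=m^h=2^K,\qquad \cB=\{0,\dots,m-1\}^h .
\]
For $a\in\cB$, let $\bar a\in\F_2^K$ be the concatenation of the binary expansions of its coordinates. Define $H_a(v)=(-1)^{\bar a\cdot v}$ for $v\in\F_2^K$. The $q$ functions $H_a$ are orthonormal for the uniform distribution on $\F_2^K$. Let $[q]$ be the set of $K$-bit strings. Fix a nonempty set $\Gamma\subseteq\cB$ and an integer $j\ge0$, and put $p=2^{-j}$.

\begin{defn}\label{def:planted}
Let $\nu_0$ be the uniform distribution on
\[
\cX=\{0,1\}^j\times[q]\times[q]\times\cB\times\F_2^K\times\{\pm1\},
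\]
whose points we write as $x=(\eta,c,\ell,b,v,u)$. Let $t(x)=1$ if every bit of $\eta$ is $1$, and $t(x)=0$ otherwise; in particular $t\equiv1$ when $j=0$. A \emph{secret} is a tuple $\omega=(a_c,s_c,\chi_c)_{c\in[q]}$ with $a_c\in\Gamma$, $s_c\in\{\pm1\}^{\cB}$ and $\chi_c\in\{\pm1\}^{[q]}$. Let $\Omega$ be the set of all secrets. For $\omega\in\Omega$ define
\[
S_\omega(x)=\chi_c(\ell)\,s_c(b)\,H_{a_c}(v),\qquad
\nu_\omega(x)=\big(1+t(x)\,u\,S_\omega(x)\big)\,\nu_0(x).
\]
\end{defn}

Since $S_\omega$ and $t$ do not depend on $u$, each $\nu_\omega$ is a probability distribution. The bits $\eta$ serve only to give the dependence on $\eps$.

\begin{lemma}\label{lem:planted}
For every $\omega\in\Omega$ we have $\TV{\nu_0}{\nu_\omega}=p/2$. Moreover, if $L\le\sqrt{q^3|\Gamma|}/(3p)$, then
\[
\TV{\nu_0^{\otimes L}}{\E_\omega\,\nu_\omega^{\otimes L}}\le\frac15 .
\]
\end{lemma}

\begin{proof}
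The first claim holds because $|\nu_\omega/\nu_0-1|=t$, which has mean $p$ under $\nu_0$.

For the second, let $D$ be the second moment, under $\nu_0^{\otimes L}$, of the density of $\E_\omega\nu_\omega^{\otimes L}$ with respect to $\nu_0^{\otimes L}$. By the Cauchy--Schwarz inequality, the distance is at most $\frac12\sqrt{D-1}$. Let $\omega$ and $\omega'$ be independent uniform secrets. Orthonormality of the functions $H_a$ gives
\[
\E_{\nu_0}\Big[\frac{\nu_\omega}{\nu_0}\cdot\frac{\nu_{\omega'}}{\nu_0}\Big]
=1+p\,\E_{\nu_0}[S_\omega S_{\omega'}]
=1+\frac pq\sum_{c\in[q]}\Ind\{a_c=a'_c\}\,X_cY_c,
\]
where
\[
X_c=\frac1q\sum_{\ell}\chi_c(\ell)\chi'_c(\ell),\qquad Y_c=\frac1q\sum_b s_c(b)s'_c(b).
\]
The variables $\Ind\{a_c=a_c'\}$, $X_c$ and $Y_c$, over all $c$, are mutually independent. Each indicator has mean $1/|\Gamma|$. Each $X_c$ and each $Y_c$ is an average of $q$ independent uniform signs.

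Put $\xi=Lp/q$. The inner product above is nonnegative, and $D$ is the expectation of its $L$-th power. Using $1+y\le\e^y$, we get
\begin{equation}\label{eq:second}
D\le\Big(1+\frac{\E\,\e^{\xi XY}-1}{|\Gamma|}\Big)^q,
\end{equation}
where $X$ and $Y$ are independent averages of $q$ uniform signs. Such an average satisfies $\E\,\e^{yX}\le\e^{y^2/(2q)}$ for every real $y$. Our assumption on $L$ gives $\xi^2/q^2\le|\Gamma|/(9q)\le1/9$. Hence, with $g$ an independent standard Gaussian,
\[
\E\,\e^{\xi XY}\le\E\,\e^{\xi^2Y^2/(2q)}=\E\,\e^{g\xi Y/\sqrt q}\le\E\,\e^{g^2\xi^2/(2q^2)}
=\Big(1-\frac{\xi^2}{q^2}\Big)^{-1/2}\le1+\frac{\xi^2}{q^2}.
\]
Substituting in~\eqref{eq:second},
\[
D\le\exp\Big(\frac{\xi^2}{q|\Gamma|}\Big)=\exp\Big(\frac{L^2p^2}{q^3|\Gamma|}\Big)\le\e^{1/9}.
\]
The claim follows since $\frac12\sqrt{\e^{1/9}-1}<\frac15$.
\end{proof}

\section{Proof of the main result for the Ising model: Theorem~\ref{thm:main}}\label{sec:proof}

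\noindent\textbf{The sign gadget.}\ \ Let $\|\cdot\|$ be the Euclidean norm and let $T>1$. We call the pair $(\Gamma,T)$ \emph{separated} if
\begin{equation}\label{eq:sep}
\sum_{\gamma\in\Gamma\setminus\{a\}}T^{-\|\gamma-a\|^2}\le\frac12\qquad\text{for every }a\in\Gamma .
\end{equation}
Let $\cZ=\{0,\dots,2m-2\}^h$, so that $|\cZ|\le2^hq$. For $z\in\cZ$, $a\in\Gamma$ and $s\in\{\pm1\}^\cB$, define
\[
\phi_z(b,v)=\begin{cases}T^{-\|z-b\|^2}H_{z-b}(v)&\text{if }z-b\in\Gamma,\\0&\text{otherwise,}\end{cases}
\qquad
\theta_z(a,s)=\begin{cases}T^{2\langle a,z\rangle}s(z-a)&\text{if }z-a\in\cB,\\0&\text{otherwise.}\end{cases}
\]
The gadget is the function
\begin{equation}\label{eq:A}
A_{a,s}(b,v)=\sum_{z\in\cZ}\theta_z(a,s)\,\phi_z(b,v).
\end{equation}
Note that $\phi_z$ does not depend on $(a,s)$, and $\theta_z$ does not depend on $(b,v)$. At most $q$ terms of the sum are nonzero, so
\begin{equation}\label{eq:W}
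|\theta_z(a,s)|\le W\quad\text{and}\quad|A_{a,s}(b,v)|\le qW,\qquad\text{where }W=T^{4m^2h}.
\end{equation}

We need two facts about the gadget, both proved in Section~\ref{sec:gadget}. In the second, $\ent(\alpha)$ is the binary entropy in bits.

\begin{lemma}\label{lem:sign}
If $(\Gamma,T)$ is separated, then $s(b)\,H_a(v)\,A_{a,s}(b,v)\ge1/2$ for all $a\in\Gamma$, $s\in\{\pm1\}^\cB$, $b\in\cB$ and $v\in\F_2^K$.
\end{lemma}

\begin{lemma}\label{lem:code}
Let $\alpha\in(0,1/2)$ and $T=2^{\lceil2w/\alpha\rceil}$. There is a set $\Gamma\subseteq\cB$ such that:
\begin{enumerate}
\item $(\Gamma,T)$ is separated;
\item all elements of $\Gamma$ have the same squared norm $R$;
\item $|\Gamma|\ge q^{1-\ent(\alpha)}/(2m^2h)$;
\item whether $a\in\Gamma$ can be decided from $\bar a$ by a Boolean circuit of size $K^{O(1)}$.
\end{enumerate}
\end{lemma}

\medskip\noindent\textbf{Testing instance construction.}\ \ We pass from $\nu_\omega$ to an Ising model in three steps. The first produces a positive density with few parameters. Let $(\Gamma,T)$ be separated and let $\lambda>0$. For a secret $\omega$, write $A_c=A_{a_c,s_c}$ and define
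\begin{equation}\label{eq:F}
F_\omega(x)=t(x)\Big(\lambda\,u\,\chi_c(\ell)\,A_c(b,v)-\ln\cosh\big(\lambda A_c(b,v)\big)\Big),
\qquad\tilde\nu_\omega=\e^{F_\omega}\,\nu_0 .
\end{equation}
We also set $F_0=0$ and $\tilde\nu_0=\nu_0$.

\begin{lemma}\label{lem:density}
Each $\tilde\nu_\omega$ is a probability distribution, and $\TV{\tilde\nu_\omega}{\nu_\omega}\le\e^{-\lambda}$. There is a list of $q^2|\cZ|+q^3$ functions on $\cX$ whose span contains $F_\omega$ for every $\omega\in\Omega$.
\end{lemma}

The second step makes the exponent quadratic. Let $J$ be a graph on $\{1,\dots,n_1\}$. By a \emph{quadratic on $J$} we mean a multilinear polynomial $f$ of degree at most two in $g\in\{0,1\}^{n_1}$ in which $g_ig_{i'}$ appears only if $\{i,i'\}$ is an edge of $J$. We write $\|f\|_1$ for the sum of the absolute values of its coefficients, and $\pi_f$ for the distribution proportional to $\e^{f}$ on $\{0,1\}^{n_1}$.

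Encode $x\in\cX$ as a string of $j+4K+1$ bits. The \emph{wires} of a circuit are its input bits and the outputs of its gates. We write $g(x)$ for the vector of all wire values on input $x$. The map $x\mapsto g(x)$ is injective.

\begin{lemma}\label{lem:circuit}
Suppose that $K$ is even and that $\Gamma$ and $T$ are as in Lemma~\ref{lem:code}. There are a circuit with $n_1$ wires and a graph $J$ on these wires with $e_1$ edges, where
\[
n_1\le2^hq^{3/2}K^{O(1)}+O(j+1),\qquad e_1\le3\cdot2^hq^3+3n_1,
\]
with the following property. Let $n\ge n_1$ and $\lambda=n$. For every $\omega\in\Omega\cup\{0\}$ there is a quadratic $f_\omega$ on $J$ such that $\|f_\omega\|_1\le80n^2q^5W$ and $\pi_{f_\omega}$ is within distance $\e^{-n}$ of the law of $g(x)$ for $x\sim\tilde\nu_\omega$.
\end{lemma}

The third step produces an antiferromagnet of bounded degree.

\begin{lemma}\label{lem:antiferro}
Let $J$ be a graph with $n_1\ge1$ vertices and $e_1$ edges, let $d\ge3$, and suppose that
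\begin{equation}\label{eq:size}
n\ge2(n_1+1)+\frac{24(e_1+n_1)}{d}.
\end{equation}
There are a graph $G=(V,E)\in\cM(n,d)$, an integer $n_2\le n$, and an injective map
\[
\Psi:\{0,1\}^{n_1}\times\{\pm1\}^{n_2}\to\{\pm1\}^V,
\]
computed by a circuit of size $O(n)$, with the following property. For every quadratic $f$ on $J$ with $\|f\|_1\le B$, there is $\beta\in[-2B-2n,0]^E$ such that $\mu_{G,\beta}$ is within distance $\e^{-n}$ of the law of $\Psi(g,\zeta)$. Here $g\sim\pi_f$, and $\zeta$ is uniform and independent of $g$.
\end{lemma}

These three lemmas are proved in Section~\ref{subsec:lemmas}. We first deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\alpha\in(0,1/2)$ small and $w$ even and large, depending only on $\delta$, so that
\begin{equation}\label{eq:exponent}
\frac{2-\ent(\alpha)/2}{3+5/w}>\frac23-\delta .
\end{equation}
Let $q=m^h$ be the largest power of $m=2^w$ with $q^{3+5/w}\le nd$. Then $q\le n$, and $q\to\infty$ as $n\to\infty$, uniformly in $d$. Also $K=wh$ is even and $2^h=q^{1/w}$. Choose $j\ge0$ so that $3\eps\le p<6\eps$; then $j\le\log_2n$. Take $\Gamma$ and $T$ from Lemma~\ref{lem:code}, and let $\lambda=n$.

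We check that the construction fits in $n$ vertices. Since $q^{3/2+5/(2w)}\le\sqrt{nd}\le n$, the quantities in Lemma~\ref{lem:circuit} satisfy
\[
n_1\le n\,q^{-3/(2w)}K^{O(1)}+O(\log n)=o(n),
\qquad
\frac{e_1+n_1}{d}\le3n\,q^{-4/w}+4n_1=o(n).
\]
So $n\ge n_1$ and~\eqref{eq:size} hold for large $n$. Apply Lemma~\ref{lem:antiferro} to $J$ and to each $f_\omega$, with $B=80n^2q^5W$. This gives a single graph $G\in\cM(n,d)$ and weights $\beta^\omega$ for $\omega\in\Omega\cup\{0\}$. By~\eqref{eq:W} we have $W=q^{4m^2\lceil2w/\alpha\rceil/w}$, and the exponent depends only on $\delta$. Hence $2B+2n\le n^C$ for some $C=C(\delta)$.

For a distribution $\nu$ on $\cX$, let $\nu^\sharp$ be the law of $\Psi(g(x),\zeta)$, where $x\sim\nu$ and $\zeta$ is uniform and independent of $x$. Lemmas~\ref{lem:density}, \ref{lem:circuit} and~\ref{lem:antiferro} give
\begin{equation}\label{eq:close}
\TV{\mu_0}{\nu_0^\sharp}\le2\e^{-n},\qquad\TV{\mu_\omega}{\nu_\omega^\sharp}\le3\e^{-n}\quad(\omega\in\Omega).
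\end{equation}
The first inequality proves part~3.

Since $x$ can be recovered from $\Psi(g(x),\zeta)$, the map $\nu\mapsto\nu^\sharp$ preserves total variation distance. By Lemma~\ref{lem:planted} and~\eqref{eq:close},
\[
\TV{\mu_0}{\mu_\omega}\ge\frac p2-5\e^{-n}\ge\frac{3\eps}2-5\e^{-n}>\eps
\]
for large $n$, because $\eps\ge1/n$. This proves part~1.

For part~2, the choice of $q$ gives $q>(nd)^{1/(3+5/w)}/m$, and $h=O(\log n)$. So Lemma~\ref{lem:code} and~\eqref{eq:exponent} imply, for large $n$,
\[
\frac{\sqrt{q^3|\Gamma|}}{3p}\ge\frac{q^{2-\ent(\alpha)/2}}{18\,\eps\sqrt{2m^2h}}\ge\frac{(nd)^{2/3-\delta}}{\eps}.
\]
Thus Lemma~\ref{lem:planted} applies to every $L\le(nd)^{2/3-\delta}/\eps$. Passing each sample through the randomized map $x\mapsto\Psi(g(x),\zeta)$ cannot increase the distance in that lemma. Since $L\le n^{7/3}$, we conclude from~\eqref{eq:close} that
\[
\TV{\mu_0^{\otimes L}}{\E_\omega\,\mu_\omega^{\otimes L}}\le\frac15+5L\e^{-n}\le\frac14
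\]
for large $n$.
\end{proof}

\subsection{From signs to spins: proofs of Lemmas~\ref{lem:density}, \ref{lem:circuit} and~\ref{lem:antiferro}}\label{subsec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:density}]
For $\kappa\in\{\pm1\}$ and real $y$ we have $\e^{\kappa y}/\cosh y=1+\kappa\tanh y$. Taking $\kappa=u\chi_c(\ell)$ gives
\[
\e^{F_\omega(x)}=1+t(x)\,u\,\chi_c(\ell)\tanh\big(\lambda A_c(b,v)\big).
\]
The average of this over $u$ is $1$, so $\tilde\nu_\omega$ is a probability distribution. By Lemma~\ref{lem:sign}, $A_c(b,v)$ has sign $s_c(b)H_{a_c}(v)$ and absolute value at least $1/2$. Since $1-\tanh y\le2\e^{-2y}$, the densities of $\tilde\nu_\omega$ and $\nu_\omega$ with respect to $\nu_0$ differ by at most $2\e^{-\lambda}$ at every point. This gives the bound on the distance.

Finally, \eqref{eq:A} and~\eqref{eq:F} give
\begin{equation}\label{eq:expand}
\begin{split}
F_\omega(x)={}&\sum_{c',\ell',z}\lambda\,\chi_{c'}(\ell')\,\theta_z(a_{c'},s_{c'})\cdot
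\Big[t(x)\,u\,\Ind\{(c,\ell)=(c',\ell')\}\,\phi_z(b,v)\Big]\\
&-\sum_{c',b',v'}\ln\cosh\big(\lambda A_{c'}(b',v')\big)\cdot\Big[t(x)\,\Ind\{(c,b,v)=(c',b',v')\}\Big].
\end{split}
\end{equation}
The functions in square brackets do not depend on $\omega$. There are $q^2|\cZ|$ of them in the first sum and $q^3$ in the second.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:circuit}]
Split the $2K$ bits of $(c,\ell)$ into a string $y_1$ of length $3K/2$ and a string $y_2$ of length $K/2$. Split the $3K$ bits of $(c,b,v)$ into strings $y_3$ and $y_4$, each of length $3K/2$. For all strings $r$ of the appropriate length, all $z\in\cZ$ and $\kappa\in\{\pm1\}$, define the Boolean functions
\begin{align*}
P_r&=t(x)\,\Ind\{y_1=r\}, & Q_{r,z,\kappa}&=\Ind\{y_2=r,\ z-b\in\Gamma,\ uH_{z-b}(v)=\kappa\},\\
P'_r&=t(x)\,\Ind\{y_3=r\}, & Q'_r&=\Ind\{y_4=r\}.
\end{align*}
There are $3q^{3/2}+2q^{1/2}|\cZ|\le5\cdot2^hq^{3/2}$ such functions. Our circuit consists of two-input \textsc{nand} gates. It computes $t(x)$ with $O(j+1)$ gates, and then computes each of the functions above on its own wire. By part~4 of Lemma~\ref{lem:code}, each takes $K^{O(1)}$ gates. This gives the bound on $n_1$.

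By part~2 of Lemma~\ref{lem:code}, the nonzero values of $\phi_z$ are $\pm T^{-R}$. So every bracket in the first sum of~\eqref{eq:expand} has the form
\[
T^{-R}\,P_r\,\big(Q_{r',z,+1}-Q_{r',z,-1}\big),
\]
and every bracket in the second sum has the form $P'_r\,Q'_{r'}$. Therefore $F_\omega(x)=\hat F_\omega(g(x))$ for a quadratic polynomial $\hat F_\omega$ in the wire variables. Its monomials lie in a fixed set of $2q^2|\cZ|+q^3\le3\cdot2^hq^3$ products of two wires. By~\eqref{eq:W} and the inequality $0\le\ln\cosh y\le|y|$, every coefficient has absolute value at most $nqW$. Since $2^h\le q$,
\[
\|\hat F_\omega\|_1\le B_0:=3nq^5W .
\]
We take $\hat F_0=0$.

To a gate with inputs $g_1,g_2$ and output $g_3$ we attach the polynomial
\[
g_1g_2+2g_1g_3+2g_2g_3-2g_1-2g_2-3g_3+3,
\]
replacing $g_1g_2$ by $g_1$ if the two inputs are the same wire. On $\{0,1\}^3$ it is $0$ when $g_3=1-g_1g_2$, and at least $1$ otherwise. Let $\Pen$ be the sum of these polynomials over all gates. Then $\Pen$ is $0$ on the vectors $g(x)$, it is at least $1$ on all other vectors in $\{0,1\}^{n_1}$, and $\|\Pen\|_1\le15n_1$. Let $J$ consist of the fixed set of products above and the at most three pairs from each gate. This gives the bound on $e_1$.

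Now put $\Lambda=B_0+2n$ and $f_\omega=\hat F_\omega-\Lambda\,\Pen$. Then $\|f_\omega\|_1\le B_0+15n\Lambda\le80n^2q^5W$. The vectors $g(x)$ have total weight $\sum_x\e^{F_\omega(x)}=|\cX|\ge1$. Conditioned on this set, $\pi_{f_\omega}$ is exactly the law of $g(x)$ for $x\sim\tilde\nu_\omega$. All other vectors together have weight at most $2^{n_1}\e^{B_0-\Lambda}\le\e^{-n}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:antiferro}]
Let $J^+$ be $J$ with one more vertex $0$, joined to all the others. It has $e_1+n_1$ edges. Let $\Delta_i\ge1$ be the degree of $i$ in $J^+$.

To build $G$, replace each vertex $i$ of $J^+$ by a path with $2k_i$ vertices, where $k_i=\lceil2\Delta_i/(d-2)\rceil$. Call the vertices of each path \emph{even} and \emph{odd} in alternation. For each edge $\{i,i'\}$ of $J^+$ with $i<i'$, add two edges to $G$:
\begin{enumerate}
\item an \emph{even link}, from an even vertex of path $i$ to an even vertex of path $i'$;
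\item an \emph{odd link}, from an even vertex of path $i$ to an odd vertex of path $i'$.
\end{enumerate}
Path $i$ meets $2\Delta_i\le k_i(d-2)$ links and has $k_i$ vertices of each parity. So we can choose the endpoints in such a way that each vertex meets at most $d-2$ links. The resulting graph is simple and has maximum degree at most $d$. Its number of vertices is
\[
\sum_i2k_i\le2(n_1+1)+\frac{8(e_1+n_1)}{d-2}\le n,
\]
by~\eqref{eq:size} and $d-2\ge d/3$. Add isolated vertices to make the total exactly $n$.

Call a configuration \emph{proper} if no path edge has equal spins at its ends. In a proper configuration, the even vertices of path $i$ have a common spin $\tau_i$, and the odd ones have spin $-\tau_i$. Let $\zeta$ consist of $\tau_0$ and the spins of the isolated vertices. Define $\Psi(g,\zeta)$ to be the proper configuration with this $\zeta$ and with $\tau_i=\tau_0(2g_i-1)$ for $i\ge1$. This is a bijection onto the proper configurations, and it has a circuit of size $O(n)$.

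Now let $f$ be a quadratic on $J$ with $\|f\|_1\le B$. Substituting $g_i=(1+\tau_0\tau_i)/2$ and using $\tau_0^2=1$, we can write
\[
f(g)=\text{const}+\sum_{\{i,i'\}\in J^+}\rho_{ii'}\,\tau_i\tau_{i'},\qquad\text{with}\quad\sum_{\{i,i'\}\in J^+}|\rho_{ii'}|\le B .
\]
Give every path edge the weight $-2B-2n$. If $\rho_{ii'}\le0$, give the even link of $\{i,i'\}$ the weight $-2|\rho_{ii'}|$ and its odd link the weight $0$. If $\rho_{ii'}>0$, do the opposite. In a proper configuration, the two links together contribute $\rho_{ii'}\tau_i\tau_{i'}-|\rho_{ii'}|$ to the exponent, in both cases. Hence the weight of $\Psi(g,\zeta)$ is proportional to $\e^{f(g)}$. So $\mu_{G,\beta}$, conditioned on being proper, is the law in the statement.

Every proper configuration has weight at least $\e^{-2B}$, and every other configuration has weight at most $\e^{-2B-2n}$. The probability of not being proper is therefore at most $2^n\e^{-2n}\le\e^{-n}$.
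\end{proof}

\section{Properties of the sign gadget}\label{sec:gadget}

\subsection{The dominant term: proofs of Lemma~\ref{lem:sign} and Theorem~\ref{thm:signrank}}

\begin{proof}[Proof of Lemma~\ref{lem:sign}]
The function $\phi_z$ is nonzero at $(b,v)$ only if $z=b+\gamma$ for some $\gamma\in\Gamma$, and every such $z$ lies in $\cZ$. The power of $T$ in the corresponding term of~\eqref{eq:A} has exponent
\[
2\langle a,b+\gamma\rangle-\|\gamma\|^2=2\langle a,b\rangle+\|a\|^2-\|\gamma-a\|^2 .
\]
When $\gamma=a$ we have $z-a=b$ and $z-b=a$, so this term has sign $s(b)H_a(v)$. Therefore
\[
A_{a,s}(b,v)=T^{2\langle a,b\rangle+\|a\|^2}\Big(s(b)H_a(v)+\sum_{\gamma\in\Gamma\setminus\{a\}}\kappa_\gamma\,T^{-\|\gamma-a\|^2}\Big)
\]
for some $\kappa_\gamma\in\{-1,0,1\}$. By~\eqref{eq:sep}, the sum over $\gamma$ has absolute value at most $1/2$. The factor in front is at least $1$, because $a$ and $b$ have nonnegative coordinates.
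\end{proof}

The simplest separated pair is one-dimensional. Take
\begin{equation}\label{eq:onedim}
h=1,\qquad m=q,\qquad\Gamma=\cB=\{0,\dots,q-1\},\qquad T=8 .
\end{equation}
The sum in~\eqref{eq:sep} is then at most $2\sum_{i\ge1}8^{-i}=2/7$, and $|\cZ|=2q-1$.

\begin{proof}[Proof of Theorem~\ref{thm:signrank}]
The matrix has spectral norm $\sqrt N$, so the lower bound is Forster's theorem~\cite{Forster}. The case $N=1$ is trivial. Suppose $N=q^2$ with $q=2^K\ge2$. Index the rows by pairs $(a,a')\in\cB^2$ and the columns by pairs $(v,b)\in\F_2^K\times\cB$, so that the entries are
\[
(-1)^{\bar a\cdot v+\bar a'\cdot\bar b}=s_{a'}(b)\,H_a(v),\qquad\text{where }s_{a'}(b)=(-1)^{\bar a'\cdot\bar b}.
\]
Use the parameters~\eqref{eq:onedim}. By Lemma~\ref{lem:sign}, the real matrix with entries $A_{a,s_{a'}}(b,v)$ has these signs. By~\eqref{eq:A}, it is a sum of $2q-1$ matrices of rank at most one. If $N$ is an odd power of $2$, the matrix is a submatrix of the one of order $2N$, so its sign-rank is at most $2\sqrt{2N}<3\sqrt N$.
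\end{proof}

\subsection{A code on a sphere: proof of Lemma~\ref{lem:code}}

\begin{proof}[Proof of Lemma~\ref{lem:code}]
We use the Gilbert--Varshamov argument. At most $2^{\ent(\alpha)K}$ vectors in $\F_2^K$ have Hamming weight at most $\alpha K$. Let $K'=\lfloor\ent(\alpha)K\rfloor+1$. A given nonzero vector lies in the kernel of a uniformly random $K'\times K$ matrix over $\F_2$ with probability $2^{-K'}$. By a union bound, there is such a matrix $\Pi$ whose kernel contains no nonzero vector of weight at most $\alpha K$.

The map $a\mapsto(\|a\|^2,\Pi\bar a)$ takes at most $m^2h\cdot2^{K'}\le2m^2h\,q^{\ent(\alpha)}$ values on $\cB$. Let $\Gamma$ be a largest fiber of this map. Parts~2 and~3 are immediate. Part~4 holds because the map can be computed by a circuit of size $K^{O(1)}$.

If $a$ and $\gamma$ are distinct elements of $\Gamma$, then $\bar a$ and $\bar\gamma$ differ in more than $\alpha K$ bits. Each coordinate accounts for $w$ bits, so $a$ and $\gamma$ differ in more than $\alpha h$ coordinates. Hence $\|\gamma-a\|^2\ge\alpha h$, and $T^{-\|\gamma-a\|^2}\le2^{-2wh}=q^{-2}$. The sum in~\eqref{eq:sep} is thus at most $1/q\le1/2$, which proves part~1.
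\end{proof}

\section{Lower bounds for exponential families}\label{sec:expfam}

For a general exponential family no circuit is needed, and we can use the one-dimensional gadget.

\begin{proof}[Proof of Theorem~\ref{thm:expfam}]
Let $q\ge2$ be the largest power of $2$ with $3q^3\le k$, so that $q^3>k/24$. Use the parameters~\eqref{eq:onedim}, and choose $j\ge0$ with $3\eps\le p<6\eps$. Lemma~\ref{lem:density} gives a list of $q^2(2q-1)+q^3\le k$ functions on $\cX$. Let these be the coordinates of $\Phi$, padded with zeros. The resulting exponential family contains $\nu_0$, and it contains $\tilde\nu_\omega$ for every $\omega\in\Omega$ and every $\lambda>0$.

Put $L_0=q^2/(3p)$, and choose $\lambda$ so large that $\e^{-\lambda}<\eps/2$ and $L_0\e^{-\lambda}\le1/20$. By Lemmas~\ref{lem:planted} and~\ref{lem:density}, for all $\omega\in\Omega$ and $L\le L_0$,
\[
\TV{\nu_0}{\tilde\nu_\omega}\ge\frac p2-\e^{-\lambda}>\eps,
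\qquad
\TV{\nu_0^{\otimes L}}{\E_\omega\,\tilde\nu_\omega^{\otimes L}}\le\frac15+L\e^{-\lambda}\le\frac14 .
\]
As in the proof of Theorem~\ref{thm:known}, no tester can succeed with $L\le L_0$ samples. Finally,
\[
L_0>\frac{(k/24)^{2/3}}{18\,\eps}>\frac{k^{2/3}}{150\,\eps}.\qedhere
\]
\end{proof}

\section{Discussion}\label{sec:disc}

We have not determined the exact exponent. For constant $\eps$, the sample complexity of identity testing for $n$-vertex Ising models now lies between $n^{4/3-o(1)}$ and $O(n^2)$. For exponential families of dimension $k$, the worst case lies between $\Omega(k^{2/3})$ and $O(k)$. Testing is therefore not always quadratically cheaper than learning, but it is open whether it is always polynomially cheaper. A larger lower bound would need a different hard family. For constant $\eps$ ours is concentrated on $O(q^4)$ known points, so $O(q^2)$ samples suffice to test it.

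Our models have weights of many different sizes, up to $n^{C}$, and $C$ grows as $\delta$ decreases. The results do not cover the setting of~\cite{BBCSV} in which all edges have a common weight. They also do not cover ferromagnetic models or proper colorings. It would be interesting to know which of these classes obey the square-root law.

\end{document}
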